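\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Pr}{{\bf Pr}}
\newcommand{\E}{{\bf E}}
\newcommand{\U}{{\cal U}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\cor}{{\rm cor}}
\newcommand{\conv}{{\rm conv}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\op}{{\rm op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{A Characterization of the\\ Testable Noise-Stable Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every noise-stable class of Boolean functions that is closed under substituting literals for variables is testable with one-sided error and a number of queries that does not depend on the number of variables. This is a counterpart of the theorem of Alon and Shapira on hereditary graph properties. It applies, for example, to Halfspace, Intersection of $k$ Halfspaces, size-$s$ Threshold Circuit, size-$s$ ReLU Network and large-margin votes of arbitrarily many halfspaces.

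We also prove two characterizations for noise-stable classes that are invariant under permuting and negating variables. If such a class is closed under adding and fixing variables, then it is testable with one-sided error if and only if it is closed under identifying variables. Without further assumptions, it is testable with two-sided error if and only if the distance to it is preserved by a random identification of the variables. In particular, testability implies that the distance to the class can be estimated.

The approach takes from Bshouty~\cite{Bsh19} the idea of collapsing each set of a random partition to one variable, and shows that it works for functions that are far from every junta.
\end{abstract}

\section{Introduction}

A basic problem in property testing is to determine which properties can be tested with a constant number of queries. For dense graphs the answer is known. Hereditary properties are testable with one-sided error, and are essentially the only such properties~\cite{AS08}. Every tester can be made canonical~\cite{GT03}, testability implies distance estimation~\cite{FN07}, and the testable properties have been characterized~\cite{AFNS09,LS10}. There is a parallel theory for linear-invariant and affine-invariant properties~\cite{BGS10,HL13,Yos14,TZ20}.

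The classes of Boolean functions studied in learning theory have far fewer symmetries. Blais, Weinstein and Yoshida~\cite{BWY15} pose the characterization of the testable properties that are closed under relabeling the variables as an open problem. The general positive results that we know for such classes concern functions that can be approximated by juntas~\cite{DLM07,CGM11,Bsh19}. Beyond juntas the situation is delicate even for very simple functions. Matulef et al.\ gave a two-sided tester for halfspaces that makes $poly(1/\epsilon)$ queries~\cite{MORS10}, and proved that the subclass of halfspaces with weights $\pm1$ has no constant-query tester~\cite{MORS09}. De, Mossel and Neeman~\cite{DMN19,DMN21} gave testers and distance estimators for smooth functions of $k$ linear forms. Their results are for Gaussian space, where the classes are invariant under all rotations.

In this paper we solve the characterization problem for the classes that are {\it noise stable}, in the sense of Benjamini, Kalai and Schramm~\cite{BKS99}, and are invariant under permuting and negating variables. Noise stability means that, for each accuracy, all the functions in the class can be approximated by real polynomials of one fixed degree. This holds for all the classes that can be approximated by juntas, and for every class of functions of a bounded number of linear or bounded-degree polynomial threshold functions.

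\subsection{Results}

A {\it projection} of a function is obtained by substituting a literal for each of its variables. In a {\it random projection to $m$ variables}, the literals are chosen independently and uniformly from $\pm y_1,\ldots,\pm y_m$. Let $C$ be a noise-stable class that is invariant under permuting and negating variables. We prove the following.

\begin{enumerate}
\item If $C$ is closed under projections, then it has a one-sided non-adaptive constant-query tester. The tester reads one random projection of the input and checks that it is in $C$ (Theorem~\ref{main}).
\item If $C$ is closed under adding irrelevant variables and under fixing variables, then closure under projections is also necessary for one-sided testing, even with adaptive queries (Theorem~\ref{onesided}).
\item $C$ has a two-sided constant-query tester if and only if random projections approximately preserve the distance to $C$. Therefore, if $C$ is testable then the distance to $C$ can be estimated with a constant number of non-adaptive queries (Theorem~\ref{twosided}).
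\end{enumerate}

Table~\ref{TABLE} compares these results with earlier work, and Section~\ref{results} gives examples. We are not aware of an earlier one-sided constant-query tester even for a single halfspace over the Boolean cube.

\begin{table}[h!]
\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
{\bf Class of Functions}&{\bf Domain}&{\bf With $O_\epsilon(1)$ Queries}&{\bf Reference}\\
\hline\hline
Concise classes close to juntas & Cube & two-sided & \cite{DLM07,CGM11,Bsh19}\\
\hline
Halfspace & Cube & two-sided & \cite{MORS10}\\
\hline
Halfspace with weights $\pm1$ & Cube & not testable & \cite{MORS09}\\
\hline
Smooth functions of $k$ linear forms & Gaussian & distance estimation & \cite{DMN21}\\
\hline
Every stable class that is & Cube & one-sided, and & This Paper\\
closed under projections & & distance estimation & \\
\hline
Every testable stable symmetric class & Cube & distance estimation & This Paper\\
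\hline
\end{tabular}
\end{center}
\caption{Earlier results and the results of this paper.}
\label{TABLE}
\end{table}

The proofs use compactness and give no explicit bound on the number of queries. No bound in terms of $\epsilon$ and the stability of the class alone is possible (Remark~\ref{nobound}). The characterization problem remains open for classes that are not noise stable or are not invariant under negations.

\subsection{Notations}

Let $[n]=\{1,\ldots,n\}$ and $Q_n=\{-1,1\}^n$, with the uniform distribution. Boolean functions take values in $\{-1,1\}$, and $\sgn(0)=1$. The coordinatewise product of $x,u\in Q_n$ is $x*u$. For $f,g:Q_n\to\mathbb R$ we write $\ip fg=\E[fg]$ and $\|f\|=\ip ff^{1/2}$. The Fourier expansion is $f=\sum_S\hat f(S)\chi_S$, where $\chi_S(x)=\prod_{i\in S}x_i$. Its parts with $|S|=d$, $|S|\le d$ and $|S|>d$ are $f^{=d}$, $f^{\le d}$ and $f^{>d}$. We call $f$ {\it homogeneous of degree $d$} if $f=f^{=d}$. We put $D_if=\sum_{S\ni i}\hat f(S)\chi_{S\setminus\{i\}}$. A {\it literal} is a function $\pm x_i$.

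A {\it projection} $R=(\pi,\sigma)$ from $Q_m$ to $Q_n$ consists of a map $\pi:[n]\to[m]$ and a string $\sigma\in Q_n$. We define
$$Ry=(\sigma_1y_{\pi(1)},\ldots,\sigma_ny_{\pi(n)})\qquad\mbox{and}\qquad f_R(y)=f(Ry).$$
In a {\it random projection}, $\pi$ and $\sigma$ are uniform and independent. When $m\le n$ we may also regard $f_R$ as a function on $Q_n$ that ignores the last $n-m$ variables.

A {\it class} is a sequence $C=(C_n)_{n\ge1}$, where $C_n$ is a nonempty set of Boolean functions on $Q_n$. We say that $C$ is
\begin{itemize}
\item {\it symmetric} if each $C_n$ is closed under permuting and negating the variables;
\item {\it closed under projections} if $h_R\in C_m$ for all $m,n$, all $h\in C_n$ and all projections $R$ from $Q_m$ to $Q_n$;
\item {\it stable} (or {\it noise stable}) if for every $\eta>0$ there is $d$ such that $\|h^{>d}\|\le\eta$ for all $n$ and all $h\in C_n$.
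\end{itemize}
A class that is closed under projections is symmetric. For $f:Q_n\to\mathbb R$ let
$$\cor(f)=\max_{h\in C_n}\ip fh .$$
Then $|\cor(f)-\cor(g)|\le\|f-g\|$, and the maximum does not change if it is taken over the convex hull $\conv(C_n)$. For Boolean $f$, the distance $\dist(f,C_n)=\min_{h\in C_n}\Pr[f\ne h]$ equals $(1-\cor(f))/2$.

\subsection{The Model}

An {\it $\epsilon$-tester} for $C_n$ is a randomized algorithm that queries a Boolean function $f$ on $Q_n$. With probability at least $2/3$ it accepts if $f\in C_n$, and with probability at least $2/3$ it rejects if $\dist(f,C_n)\ge\epsilon$. It is {\it one-sided} if it accepts every $f\in C_n$ with probability $1$. An {\it $\epsilon$-estimator} outputs, with probability at least $2/3$, a number within $\epsilon$ of $\dist(f,C_n)$. An algorithm is {\it non-adaptive} if it chooses all its queries in advance.

The class $C$ is {\it testable} if for every $\epsilon>0$ there is $q$ such that, for every $n$, some $\epsilon$-tester for $C_n$ makes at most $q$ queries. {\it One-sided testable} and {\it estimable} are defined in the same way. The algorithms may depend on $n$ arbitrarily.

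\section{Overview of the Tester}

\subsection{A Bird's Eye View}

The tester is in Figure~\ref{tester}. If $C$ is closed under projections, it never rejects a function in $C$. The difficulty is the converse. From a function in $C$ that is close to $f_R$, we must produce a function in $C$ that is close to $f$.

\begin{figure}[h!]
\begin{center}
\fbox{\fbox{\begin{minipage}{33em}
{\bf Project}$(f,m)$\\
{\it Input}: An oracle for a Boolean function $f$ on $Q_n$, where $n\ge m$.\\[4pt]
1.\ \ Put each $i\in[n]$ into one of $X_1,\ldots,X_m$, independently and uniformly.\\
2.\ \ Choose $\sigma\in Q_n$ uniformly.\\
3.\ \ Let $F$ be $f$ with $\sigma_iy_j$ substituted for $x_i$, for all $j\in[m]$ and $i\in X_j$.\\
4.\ \ Return the truth table of $F$, using $2^m$ queries to $f$.\\[8pt]
{\bf TesterStable$C$}$(f,m)$\\[4pt]
1.\ \ $F\gets${\bf Project}$(f,m)$.\\
2.\ \ If $F\in C_m$ then ``accept'' else ``reject''.
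\end{minipage}}}
\end{center}
\caption{The tester. The function $F$ is $f_R$ for a random projection $R$.}
\label{tester}
\end{figure}

The analysis has three stages.

\paragraph{Stage 1: Finding hidden variables.} Since $C$ is stable, only the low-degree part of $f$ affects $\cor(f)$. We approximate this part by $\Phi(Z_1,\ldots,Z_r)$, where $\Phi$ is a polynomial. Each $Z_s$ is either a literal or a homogeneous polynomial that has almost no correlation with a product of polynomials of lower degree. We call $Z$ a {\it regular system}. Its members behave like independent signs and Gaussians, and they play the role of the relevant variables of a junta.

\paragraph{Stage 2: Projecting the hidden variables.} A random projection turns $Z$ into another regular system $W$ with the same degrees. So $f$ and $f_R$ are described by the same $\Phi$, and it remains to compare $\cor(\Phi(Z))$ with $\cor(\Phi(W))$.

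\paragraph{Stage 3: Exchanging the hidden variables.} Let $h\in C$ be optimal for $\Phi(Z)$. We project $h$ and $Z$ together to a cube of fixed dimension $\nu$. In the limit, $Z$ becomes a list $\Gamma$ of random literals and random polynomials with Gaussian coefficients. We show that the average of the projection of $h$, given $\Gamma$, is $w\mapsto H(\Gamma(w))$, for a function $H$ that does not depend on $\nu$. This average lies in $\conv(C_\nu)$. Since a Gaussian density is positive everywhere, we may replace $\Gamma$ by a slightly perturbed copy of {\it any} system $W$ with the same degrees. This gives a member of the convex hull of $C$ that correlates with $\Phi(W)$ almost as well as $h$ correlates with $\Phi(Z)$.

\subsection{Digest: Our approach vs the earlier ones}

Bshouty~\cite{Bsh19} partitions the variables at random and substitutes one variable for all the variables in a set. Closure under projections keeps the resulting function $F$ in the class, and it remains to test a function of few variables. Queries that are constant on the sets of a random partition also appear in~\cite{CGM11}. We use the same construction, with random signs. The signs make each query uniform, which matters when $f$ has many relevant variables.

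The main difference is in the way back from $F$ to $f$. In~\cite{Bsh19} each set contains at most one relevant variable, and one can test that $F$, applied to these variables, is close to $f$. For the majority function, no function of few variables is close to $f$. Stage~3 replaces this step.

Regular systems are a version of the eigenregular decompositions of De and Servedio~\cite{DS14}. Lemma~\ref{clt} is a central limit theorem of the kind proved in~\cite{NP05,NPR10,DS14}. We give short proofs of the forms that we need. Dimension reduction for polynomials in Gaussian space was developed in~\cite{DMN17,GKR18}. The use of limits to analyze testers follows Lov\'asz and Szegedy~\cite{LS10}, and the plan of Section~\ref{general} follows the estimation theorems of~\cite{FN07,HL13}.

\section{Preparing the Target}

In this section we carry out Stages 1 and 2. The standard facts that we use are stated in Appendix~A.

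\subsection{Preliminaries}

\begin{lemma}\label{proj}
Let $R$ be a random projection from $Q_m$ to $Q_n$, let $f:Q_n\to\mathbb R$ and let $d\ge0$. Then
\begin{enumerate}
\item $\E\|f_R\|^2=\|f\|^2$.
\item $\E\|(f_R)^{\le d}-(f^{\le d})_R\|^2\le (d+1)^2\|f\|^2/m$.
\item If $f$ is homogeneous of degree $d$, then $\E\|f_R-(f_R)^{=d}\|^2\le d^2\|f\|^2/m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let ${\rm odd}(S)$ be the set of all $j$ for which $|S\cap\pi^{-1}(j)|$ is odd. Then $(\chi_S)_R=\chi_S(\sigma)\chi_{{\rm odd}(S)}$. The signs $\chi_S(\sigma)$ are orthonormal, so for every family ${\cal F}$ of subsets of $[m]$,
$$\E\sum_{T\in{\cal F}}\widehat{f_R}(T)^2=\sum_S\hat f(S)^2\,\Pr[{\rm odd}(S)\in{\cal F}].$$
This gives {\it 1}. It also gives {\it 3}, because $\pi$ is injective on a set of size $d$ with probability at least $1-d^2/m$.

The function in {\it 2} is $((f^{>d})_R)^{\le d}$, so it suffices to bound $\Pr[|{\rm odd}(S)|\le d]$ for $|S|>d$. Expose $\pi$ on $S$ one element at a time. Each step changes the number of odd sets by $\pm1$. If the final number is at most $d$, then one of the last $d+1$ steps decreases it, and just before the last decrease it is at most $d+1$. A given step is a decrease from a value at most $d+1$ with probability at most $(d+1)/m$. The union bound gives {\it 2}.
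\end{proof}

Let $p$ be homogeneous of degree $d\ge1$. For $1\le c\le d$, let $M_c(p)$ be the matrix whose rows are the sets $S$ of size $c$, whose columns are the sets $T$ of size $d-c$, and whose entries are $\hat p(S\cup T)$. The entry is zero when $S$ and $T$ intersect. Define the seminorm
$$\kappa(p)=\max_i|\hat p(\{i\})|\ \ \mbox{ if } d=1,\qquad\quad \kappa(p)=\max_{1\le c<d}\|M_c(p)\|_\op\ \ \mbox{ if } d\ge2.$$
If $u$ and $v$ are homogeneous of degrees $c$ and $d-c$, then
\begin{equation}\label{bilinear}
\ip p{uv}=\hat u^\top M_c(p)\,\hat v .
\end{equation}
The $i$th row of $M_1(p)$ lists the coefficients of $D_ip$. Therefore
\begin{equation}\label{infl}
\|D_ip\|\le\kappa(p),\qquad \sum_i\|D_ip\|^2=d\|p\|^2,\qquad \|M_c(p)\|_F^2=\binom dc\|p\|^2 ,
\end{equation}
where $\|\cdot\|_F$ is the Frobenius norm.

\subsection{Regular Systems}

We work with sequences of functions $p=(p_t)_{t\ge1}$, where $p_t:Q_{n_t}\to\mathbb R$ and $n_t\to\infty$. We usually omit the index $t$. Limits, $O(\cdot)$ and $o(\cdot)$ refer to $t\to\infty$. The letters $\Phi$ and $\Psi$ denote real polynomials that do not depend on $t$.

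A sequence is {\it bounded} if its degrees and norms are bounded. By the Bonami and H\"older inequalities, if $Y=(Y_1,\ldots,Y_r)$ is a list of bounded sequences, then every moment of $\Phi(Y)$ is $O(1)$. For the same reason, if $Y'$ is another such list and $\|Y_s-Y_s'\|\to0$ for all $s$, then
\begin{equation}\label{cont}
\|\Phi(Y)-\Phi(Y')\|\to0 .
\end{equation}

\begin{definition}
A sequence is {\rm literal} if each of its terms is a literal. It is {\rm flat of degree} $d\ge1$ if it is bounded, its terms are homogeneous of degree $d$, and $\kappa(p_t)\to0$.

A {\rm regular system} is a finite list $Z=(Z_1,\ldots,Z_r)$ of literal and flat sequences such that $\ip{Z_s}{Z_{s'}}\to\delta_{ss'}$ for all $s,s'$. Its {\rm type} records which members are literal, and the degree $d_s$ of each member.
\end{definition}

Given a type, let $\zeta=(\zeta_1,\ldots,\zeta_r)$ have independent coordinates, where $\zeta_s$ is a uniform sign if $Z_s$ is literal and a standard Gaussian if $Z_s$ is flat. The next lemma shows in particular that, for uniform $x$, $Z(x)$ converges in distribution to $\zeta$.

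\begin{lemma}\label{clt}
Let $Y$ be a finite list of flat and literal sequences. Suppose that the literals are on distinct variables and that the Gram matrix of the flat members converges to $\Sigma$. Then $Y(x)$ converges in distribution. In the limit, the flat members form a centered Gaussian vector with covariance $\Sigma$, and the literal members are uniform signs, independent of it and of each other.
\end{lemma}
\begin{proof}
Let $p$ be a flat member of degree $d$ and let $g$ be any member, of degree $e$. We first show that
\begin{equation}\label{carre}
\Big\|\sum_iD_ip\,D_ig-d\ip pg\Big\|\to0 .
\end{equation}
We have
$$\sum_iD_ip\,D_ig=\sum_{S,T}|S\cap T|\,\hat p(S)\hat g(T)\chi_{S\triangle T}=\sum_{c=1}^{\min(d,e)}c\,(pg)^{=d+e-2c}.$$
The coefficient of $\chi_V$ in $(pg)^{=d+e-2c}$ is the sum of the entries $(V_1,V_2)$ of $M_c(p)^\top M_c(g)$ over the partitions $V=V_1\cup V_2$ with $|V_1|=d-c$. There are $O(1)$ such partitions, so the norm of the $c$th term is $O(\|M_c(p)^\top M_c(g)\|_F)$. If $c<d$, then by (\ref{infl}) this is $O(\kappa(p))=o(1)$. If $c<e$, then $g$ is flat and it is $O(\kappa(g))=o(1)$. The only other possibility is $c=d=e$, and then the term is $d\ip pg$. Since $\ip pg=0$ when $d\ne e$, (\ref{carre}) follows.

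Let $\Psi$ be a monomial. Flipping $x_i$ changes $Y$ to $Y-2x_iD_iY$. By Taylor's formula,
$$D_i(\Psi(Y))=\sum_s(\partial_s\Psi)(Y)\,D_iY_s+\rho_i .$$
Here $\rho_i$ is a sum of $O(1)$ terms. Each of them is a product of a polynomial in $Y$, a power of $x_i$, and at least two factors of the form $D_iY_s$. By the H\"older and Bonami inequalities, $\|\rho_i\|=O(\sum_s\|D_iY_s\|^2)$, uniformly in $i$. By (\ref{infl}), $\sum_i|\ip{D_ip}{\rho_i}|=O(\kappa(p))=o(1)$. Since $p$ is homogeneous, (\ref{carre}) now gives
$$\E[p\,\Psi(Y)]=\frac1d\sum_i\ip{D_ip}{D_i(\Psi(Y))}=\sum_s\ip p{Y_s}\,\E[(\partial_s\Psi)(Y)]+o(1).$$
For literal $Y_s$ we have $\ip p{Y_s}\to0$. So this is the recursion that Gaussian integration by parts gives for the moments of the claimed limit. The moments that involve only literal members are already equal to those of the limit. By induction on the degree of the monomial, all the joint moments converge. The limit is determined by its moments, and the lemma follows.
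\end{proof}

\subsection{Approximating the Target}

We now show that every bounded sequence is close to a polynomial in a regular system.

\begin{lemma}\label{reg}
Let $Z$ be a regular system, possibly empty, let $p$ be a bounded sequence and let $\eta>0$. After passing to a subsequence, there are a regular system $\bar Z$ that extends $Z$ and a polynomial $\Psi$ such that $\|p-\Psi(\bar Z)\|\le\eta$ for all $t$.
\end{lemma}
\begin{proof}
Fix a non-principal ultrafilter $\U$ on the indices $t$. Until the last step of the proof, all limits are taken along $\U$, including the limit in the definition of flat. Let ${\cal E}_e$ be the space of bounded sequences that are homogeneous of degree $e$, with the inner product $\lim\ip{u_t}{v_t}$, modulo the sequences of norm zero. This is an ultraproduct of Hilbert spaces and so is a Hilbert space. Let ${\cal A}_e$ be the linear space of all the sequences of degree at most $e$ that have the form $\Phi(Y)$, for some $\Phi$ and some finite list $Y$ of literal and flat sequences.

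We prove by induction on $e$ that every element of ${\cal E}_e$ is in the closure of ${\cal A}_e$. For $e=0$ this holds because a bounded sequence of numbers has a limit along $\U$.

For $e=1$, let ${\cal D}$ be the closed span of the literal sequences. For $e\ge2$, let ${\cal D}$ be the closed span of the sequences $(uv)^{=e}$, where $u\in{\cal E}_c$, $v\in{\cal E}_{e-c}$ and $1\le c<e$. In both cases ${\cal E}_e={\cal D}\oplus{\cal D}^\perp$.

Every $g\in{\cal D}^\perp$ is flat, and hence is in ${\cal A}_e$. For $e=1$, this is seen by taking the inner product of $g_t$ with a variable that has its largest coefficient in absolute value. For $e\ge2$, fix $c$ and use (\ref{bilinear}) to choose $u_t,v_t$ of norm $1$ with $\ip{g_t}{u_tv_t}=\|M_c(g_t)\|_\op$. The left-hand side tends to zero.

Also, ${\cal D}$ is contained in the closure of ${\cal A}_e$. This is clear for $e=1$. For $e\ge2$, approximate $u$ and $v$ by $u'\in{\cal A}_c$ and $v'\in{\cal A}_{e-c}$. Then $u'v'\in{\cal A}_e$, and Bonami's inequality gives
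$$\|uv-u'v'\|\le3^{e/2}\big(\|u-u'\|\,\|v\|+\|u'\|\,\|v-v'\|\big).$$
So $uv$ is in the closure. Its homogeneous parts of degree less than $e$ are in the closure by the induction hypothesis. Therefore $(uv)^{=e}$ is in the closure too. This completes the induction.

Applying this to the homogeneous parts of $p$, we get $\Phi$ and $Y$ with $\lim\|p-\Phi(Y)\|<\eta$. Put the members of $Z$ at the front of the list $Y$. Two literal sequences either agree up to a fixed sign on a set in $\U$, or use different variables on a set in $\U$. Keep only the first of each group of the former kind. The flat sequences of a given degree form a linear space, which is orthogonal in the limit to all the literal sequences. Apply the Gram--Schmidt process to the flat members of each degree.

We obtain a list $\bar Z$ that extends $Z$ and is orthonormal in the limit. Each member of $Y$ is a fixed linear combination of the members of $\bar Z$, up to a sequence of norm zero. By (\ref{cont}), $\lim\|p-\Psi(\bar Z)\|<\eta$ for some $\Psi$. Finally, this conclusion involves only finitely many limits along $\U$. Pass to a subsequence on which all of them are ordinary limits, and discard finitely many terms.
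\end{proof}

\subsection{Querying a Regular System}

The next lemma shows that the values of a regular system on a few correlated points depend, in the limit, only on its type. For points $u^1,\ldots,u^q\in Q_n$, the $i$th {\it column} is $\omega_i=(u^1_i,\ldots,u^q_i)\in Q_q$.

\begin{lemma}\label{sample}
Let $Z$ be a regular system, let $\mu$ be a distribution on $Q_q$, and put $\theta_{ab}=\E_{\omega\sim\mu}[\omega(a)\omega(b)]$. For each $t$ let $u^1,\ldots,u^q$ be random points of $Q_{n_t}$. Suppose that, for every fixed $j$, the joint distribution of $j$ columns with distinct indices tends to $\mu^j$, uniformly over the indices. Let $z\in Q_{n_t}$ be uniform and independent of these points.

Then the array $(Z_s(z*u^a))_{s\in[r],a\in[q]}$ converges, in distribution and in all moments, to an array with independent rows. If $Z_s$ is literal, row $s$ is a sample from $\mu$ multiplied by an independent uniform sign. If $Z_s$ is flat, row $s$ is a centered Gaussian vector with covariances $\theta_{ab}^{d_s}$.
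\end{lemma}
\begin{proof}
Condition on $u=(u^1,\ldots,u^q)$ and put $Y_{s,a}(z)=Z_s(z*u^a)$. The coefficients of $Y_{s,a}$ are $\hat Z_s(S)\chi_S(u^a)$. This only changes the signs of rows and columns of the matrices $M_c$, so $\kappa(Y_{s,a})=\kappa(Z_s)$.

Let $Z_s$ and $Z_{s'}$ be flat of the same degree $d$. Put $\beta_S=\hat Z_s(S)\hat Z_{s'}(S)$ and
$$X=\ip{Y_{s,a}}{Y_{s',b}}=\sum_{|S|=d}\beta_S\,\chi_S(u^a*u^b).$$
By the Cauchy--Schwarz inequality and (\ref{infl}), we have $\sum_S|\beta_S|=O(1)$ and
$$\sum_{S\cap T\ne\emptyset}|\beta_S\beta_T|\le\sum_i\Big(\sum_{S\ni i}|\beta_S|\Big)^2\le\sum_i\|D_iZ_s\|^2\|D_iZ_{s'}\|^2=o(1).$$
By the assumption on the columns, $\E[\chi_V(u^a*u^b)]=\theta_{ab}^{|V|}+o(1)$, uniformly for $|V|\le2d$. Hence
$$\E[X]=\theta_{ab}^d\,\delta_{ss'}+o(1)\qquad\mbox{and}\qquad\E[X^2]=\theta_{ab}^{2d}\,\delta_{ss'}+o(1).$$
Members of different degrees are orthogonal. So there are events of probability $1-o(1)$, depending only on $u$, on which the Gram matrix of the flat $Y_{s,a}$ is within $o(1)$ of the claimed covariance matrix.

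Lemma~\ref{clt} applies to every sequence of outcomes $u$ in these events. Therefore, uniformly on these events, the conditional distribution of the flat rows and of the signs $Z_s(z)$ of the literal members tends to one limit, which does not depend on $u$. In this limit the flat rows are as claimed, and the signs are uniform and independent of each other and of those rows. If $Z_s$ is a literal on the variable $x_i$, then row $s$ is $Z_s(z)\,\omega_i$. These columns $\omega_i$ are determined by $u$, and they tend to independent samples from $\mu$. This proves convergence in distribution.

Each $z*u^a$ is uniform, so each entry has bounded moments of every order. Thus the moments converge too.
\end{proof}

\subsection{Projecting a Regular System}

\begin{lemma}\label{stay}
Let $Z$ be a regular system, let $m_t\to\infty$, and let $R$ be a random projection from $Q_{m_t}$ to $Q_{n_t}$. Put $W_s=((Z_s)_R)^{=d_s}$. If $Z_s$ is literal then so is $W_s$. Moreover, the following tend to zero in probability:
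\begin{enumerate}
\item $\|W_s-(Z_s)_R\|$, for all $s$.
\item $\ip{W_s}{W_{s'}}-\delta_{ss'}$, for all $s,s'$.
\item $\kappa(W_s)$, for all $s$ such that $Z_s$ is flat.
\end{enumerate}
\end{lemma}
\begin{proof}
A projection of a literal is a literal. Item {\it 1} follows from {\it 3} in Lemma~\ref{proj}. For {\it 2}, apply {\it 2} in Lemma~\ref{proj} to $Z_sZ_{s'}$ with $d=0$. It shows that $\ip{(Z_s)_R}{(Z_{s'})_R}-\ip{Z_s}{Z_{s'}}\to0$ in probability. Now use {\it 1}.

We prove {\it 3}. Write $p=Z_s$, $g=W_s$ and $d=d_s$. If $d=1$ then
$$\E[\kappa(g)^4]\le\E\sum_j\hat g(\{j\})^4\le\sum_i\hat p(\{i\})^4+\frac{3\|p\|^4}{m}=o(1).$$

Let $d\ge2$. Choose $A\subseteq[m]$ and $y^1,y^3\in Q_m$ uniformly and independently. Let $y^2$ agree with $y^3$ on $A$ and with $y^1$ outside $A$. Let $y^4$ agree with $y^1$ on $A$ and with $y^3$ outside $A$. For a function $v$ on $Q_m$ define
$$B(v)=\E[v(y^1)v(y^2)v(y^3)v(y^4)].$$
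For fixed $A$ and $v=g$, this expectation equals $\tr((NN^\top)^2)$, where $N(S,T)=\hat g(S\cup T)$ for $S\subseteq A$ and $T\subseteq[m]\setminus A$. Since $g$ is homogeneous, $N$ is a direct sum of blocks $N_0,\ldots,N_d$ and a zero block, where $N_c$ has the rows with $|S|=c$ and the columns with $|T|=d-c$.

The blocks $N_0$ and $N_d$ are vectors, and each has expected squared length $2^{-d}\|g\|^2$ over $A$. By Jensen's inequality, each contributes at least $4^{-d}\|g\|^4$ to $B(g)$. For $0<c<d$, the block $N_c$, padded with zeros, has expectation $2^{-d}M_c(g)$. It contributes at least $\E_A\|N_c\|_\op^4\ge16^{-d}\|M_c(g)\|_\op^4$. Therefore
\begin{equation}\label{box}
16^{-d}\kappa(g)^4\le B(g)-2\cdot4^{-d}\|g\|^4 .
\end{equation}

We now average over $R=(\pi,\sigma)$. We have $Ry^a=\sigma*u^a$, where $u^a_i=y^a_{\pi(i)}$. The $m$ columns of $y^1,\ldots,y^4$ are independent samples from one distribution $\mu$. For this distribution, $\theta_{12}=\theta_{23}=\theta_{34}=\theta_{14}=1/2$ and $\theta_{13}=\theta_{24}=0$. The map $\pi$ is injective on any $j$ given indices with probability at least $1-j^2/m$, so Lemma~\ref{sample} applies with $z=\sigma$. By the formula for the fourth moments of a Gaussian vector,
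$$\E_R[B(p_R)]\to\theta_{12}^d\theta_{34}^d+\theta_{13}^d\theta_{24}^d+\theta_{14}^d\theta_{23}^d=2\cdot4^{-d}.$$
By the H\"older and Bonami inequalities, $|B(g)-B(p_R)|=O(\|g-p_R\|\,\|p_R\|^3)$. The expectation of this bound tends to zero, because $\E\|g-p_R\|^2\to0$ and $\E\|p_R\|^6\le\E[p^6]=O(1)$. Finally, $\E\|g\|^4\ge(\E\|g\|^2)^2=1-o(1)$. So (\ref{box}) gives $\E[\kappa(g)^4]\to0$.
\end{proof}

\section{Testing Classes that are Closed under Projections}

The following property says that the class cannot tell two regular systems of the same type apart.

\begin{definition}
A class $C$ has the {\rm exchange property} if, for every two regular systems $Z$ and $W$ of the same type on the same cubes $Q_{n_t}$, and every polynomial $\Phi$,
$$\cor(\Phi(Z))-\cor(\Phi(W))\to0 .$$
\end{definition}

The roles of $Z$ and $W$ are symmetric, and a subsequence of a regular system is a regular system. So to verify the property we may assume that both correlations converge, and we may pass to subsequences freely. It then suffices to prove
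\begin{equation}\label{goal}
\lim\cor(\Phi(W))\ge\lim\cor(\Phi(Z)).
\end{equation}

\subsection{Testing the Closeness of $f$ to $C$ via $f_R$}

\begin{lemma}\label{preserve}
Let $C$ be a stable class with the exchange property. For every $\epsilon>0$ there is $m_0$ such that the following holds. If $n\ge m\ge m_0$, $f$ is a Boolean function on $Q_n$, and $R$ is a random projection from $Q_m$ to $Q_n$, then
\begin{equation}\label{pres}
\Pr_R\big[\,|\dist(f_R,C_n)-\dist(f,C_n)|>\epsilon\,\big]\le\epsilon .
\end{equation}
\end{lemma}
\begin{proof}
Suppose this fails for some $\epsilon<1$. Then there are $n_t\ge m_t\to\infty$ and Boolean functions $f=f_t$ for which
\begin{equation}\label{bad}
|\cor(f_R)-\cor(f)|>2\epsilon
\end{equation}
holds with probability greater than $\epsilon$. Here and below, all the functions are regarded as functions on $Q_{n_t}$.

Let $\eta=\epsilon^2/4$, and choose $d$ such that $\|h^{>d}\|\le\eta$ for all $h$ in $C$. Then every Boolean function $g$ satisfies $|\cor(g)-\cor(g^{\le d})|\le\eta$. By Lemma~\ref{reg}, on a subsequence we have $\|f^{\le d}-\Phi(Z)\|\le\eta$ for some regular system $Z$ and some $\Phi$. Hence
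$$|\cor(f)-\cor(\Phi(Z))|\le2\eta .$$
By {\it 1} and {\it 2} in Lemma~\ref{proj}, $\E\|(f_R)^{\le d}-\Phi(Z)_R\|\le\eta+o(1)$. By Markov's inequality,
\begin{equation}\label{good}
\|(f_R)^{\le d}-\Phi(Z)_R\|\le2\eta/\epsilon
\end{equation}
holds with probability at least $1-\epsilon/2-o(1)$.

So for all large $t$ we can fix $R=R_t$ such that (\ref{bad}) and (\ref{good}) hold and all the quantities in Lemma~\ref{stay} tend to zero. The list $W$ of that lemma is then a regular system of the same type as $Z$. By (\ref{cont}), $\|\Phi(Z)_R-\Phi(W)\|\to0$, and therefore
$$|\cor(f_R)-\cor(\Phi(W))|\le\eta+2\eta/\epsilon+o(1).$$
The exchange property gives $|\cor(f_R)-\cor(f)|\le3\eta+2\eta/\epsilon+o(1)$. For large $t$ this is less than $2\epsilon$, which contradicts (\ref{bad}).
\end{proof}

\subsection{Exchanging the Hidden Variables}

The following is the main lemma of the paper. It does not assume that $C$ is stable.

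\begin{lemma}\label{key}
Every class that is closed under projections has the exchange property.
\end{lemma}
\begin{proof}
We prove (\ref{goal}) in three steps.

\medskip\noindent{\bf Step 1: The function $H$.}
Choose $h=h_t\in C_{n_t}$ with $\ip{\Phi(Z)}h=\cor(\Phi(Z))$. By Lemma~\ref{clt}, on a subsequence the pair $(Z(x),h(x))$ converges in distribution to a pair $(\zeta,b)$ with $b\in\{-1,1\}$. Let $\Omega$ be the support of $\zeta$, which is a product of copies of $\{-1,1\}$ and $\mathbb R$. Fix a Borel function $H:\Omega\to[-1,1]$ with $H(\zeta)=\E[b\,|\,\zeta]$. Since the moments of $\Phi(Z)$ are bounded,
\begin{equation}\label{value}
\lim\cor(\Phi(Z))=\E[\Phi(\zeta)H(\zeta)].
\end{equation}

\medskip\noindent{\bf Step 2: Projecting to a fixed cube.}
Fix an integer $\nu\ge1$. For $w,w'\in Q_\nu$ put $\theta(w,w')=\frac1\nu\sum_jw_jw'_j$. Let $\Gamma=(\Gamma_1,\ldots,\Gamma_r)$ be independent random functions on $Q_\nu$, defined as follows. If $Z_s$ is literal, $\Gamma_s$ is a uniformly random literal. If $Z_s$ is flat, $\Gamma_s$ is a centered Gaussian process with covariance $\theta(w,w')^{d_s}$. We claim that
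\begin{equation}\label{claim}
\mbox{with probability $1$, the function $w\mapsto H(\Gamma(w))$ is in $\conv(C_\nu)$.}
\end{equation}

Let $R=(\pi,\sigma)$ be a random projection from $Q_\nu$ to $Q_{n_t}$, and put $\Gamma^t(w)=Z(Rw)$. Fix $w^0\in Q_\nu$ and put $z=Rw^0$. Then $z$ is uniform and independent of $\pi$, and
$$Rw=z*u^w,\qquad\mbox{where}\quad u^w_i=(w*w^0)_{\pi(i)}.$$
Let $\tilde\pi$ be an independent copy of $\pi$. Define $\tilde u^w$ from $\tilde\pi$ in the same way, and put $\tilde\Gamma^t(w)=Z(z*\tilde u^w)$. Given $z$, the arrays $\Gamma^t$ and $\tilde\Gamma^t$ are independent and identically distributed.

The columns of the $2\cdot2^\nu$ points $u^w,\tilde u^w$ are independent samples from a fixed distribution. The correlation between $u_i^w$ and $u_i^{w'}$ is $\theta(w,w')$, and the same holds for $\tilde u$. The correlation between $u_i^w$ and $\tilde u_i^{w'}$ is $\theta(w,w^0)\theta(w',w^0)$. By Lemma~\ref{sample}, $(\Gamma^t,\tilde\Gamma^t)$ converges in distribution to a pair $(\Gamma,\tilde\Gamma)$, where $\Gamma$ has the distribution defined above. We can write
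$$\Gamma_s(w)=\begin{cases}\zeta_s\cdot(w*w^0)_{j_s}&\mbox{if $Z_s$ is literal,}\\[2pt] \theta(w,w^0)^{d_s}\,\zeta_s+G_s(w)&\mbox{if $Z_s$ is flat.}\end{cases}$$
Here $\zeta=\Gamma(w^0)$, each $j_s$ is uniform in $[\nu]$, each $G_s$ is a centered Gaussian process, and all of these are independent. The array $\tilde\Gamma$ is given by the same formula, with the same $\zeta$ and with independent copies $\tilde j_s,\tilde G_s$. For a literal row this is the description in Lemma~\ref{sample}. For a flat row it holds because $\zeta_s$, $G_s$ and $\tilde G_s$ are jointly Gaussian and, by the correlations above, pairwise uncorrelated. In particular, $\Gamma$ and $\tilde\Gamma$ are independent given $\zeta$.

Let $\phi$ be a bounded continuous function of an array. For $a\in\Omega$ let $\bar\phi(a)$ be the expectation of $\phi(\Gamma)$ when $\zeta$ is replaced by $a$ in the formula. Then $\bar\phi$ is bounded and continuous, and $\bar\phi(\zeta)=\E[\phi(\Gamma)\,|\,\zeta]$. Since $Z(z)=\Gamma^t(w^0)$,
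\begin{eqnarray*}
\E_z\Big[\big(\E[\phi(\Gamma^t)\,|\,z]-\bar\phi(Z(z))\big)^2\Big]
&=&\E\Big[\big(\phi(\Gamma^t)-\bar\phi(Z(z))\big)\big(\phi(\tilde\Gamma^t)-\bar\phi(Z(z))\big)\Big]\\
&\to&\E\Big[\big(\phi(\Gamma)-\bar\phi(\zeta)\big)\big(\phi(\tilde\Gamma)-\bar\phi(\zeta)\big)\Big]\ =\ 0 .
\end{eqnarray*}
The value $h_R(w^0)=h(z)$ depends only on $z$. Therefore
\begin{eqnarray}
\lim\E[h_R(w^0)\phi(\Gamma^t)]&=&\lim\E[h(z)\bar\phi(Z(z))]\nonumber\\
&=&\E[H(\zeta)\bar\phi(\zeta)]\ =\ \E[H(\Gamma(w^0))\phi(\Gamma)].\label{markov}
\end{eqnarray}

Since $C$ is closed under projections, $h_R$ always lies in the finite set $C_\nu$. So on a further subsequence, $(\Gamma^t,h_R)$ converges in distribution to a pair $(\Gamma,g)$, where $g$ is a random element of $C_\nu$. Equation (\ref{markov}) holds for all $w^0$ and all $\phi$. It shows that $\E[g(w^0)\,|\,\Gamma]=H(\Gamma(w^0))$ with probability $1$, for every $w^0$. A conditional expectation of $g$ lies in $\conv(C_\nu)$, and (\ref{claim}) follows.

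Notice that (\ref{claim}) refers only to $H$ and $\nu$, and not to the further subsequence. So it holds for every $\nu$, with the same $H$.

\medskip\noindent{\bf Step 3: Moving $\Gamma$ to $W$.}
Fix $t$ and $0<\alpha<1$, and take $\nu=n_t$. Define random functions on $Q_\nu$ by
$$\Gamma'_s=\begin{cases}W_s&\mbox{if $W_s$ is literal,}\\[2pt] \alpha W_s+\sqrt{1-\alpha^2}\;\Gamma_s&\mbox{if $W_s$ is flat.}\end{cases}$$
We show that the distribution of $\Gamma'$ is absolutely continuous with respect to that of $\Gamma$. By independence, it is enough to check this for each $s$. A given literal has probability $1/(2\nu)>0$. For a flat member, expand
$$\theta(w,w')^{d_s}=\sum_Sc_S\,\chi_S(w)\chi_S(w').$$
All the $c_S$ are non-negative, and $c_S>0$ when $|S|=d_s$. So $\Gamma_s$ is distributed as $\sum_S\sqrt{c_S}\,\xi_S\chi_S$, with independent standard Gaussians $\xi_S$. It has an everywhere positive density on the span of $\{\chi_S:c_S>0\}$. This span contains $W_s$, and so $\Gamma'_s$ also has a density on it.

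Therefore (\ref{claim}) holds with $\Gamma'$ in place of $\Gamma$. For $a\in\Omega$, let $a^{(\alpha)}$ be obtained from $a$ by replacing each Gaussian coordinate $a_s$ with $\alpha a_s+\sqrt{1-\alpha^2}\,\xi_s$, where the $\xi_s$ are independent standard Gaussians. Put $H_\alpha(a)=\E[H(a^{(\alpha)})]$. For each fixed $w$, $\Gamma'(w)$ is distributed as $W(w)^{(\alpha)}$. Taking the expectation over $\Gamma'$, we get
$$H_\alpha(W)\in\conv(C_{n_t}),\qquad\mbox{and so}\qquad\cor(\Phi(W))\ge\ip{\Phi(W)}{H_\alpha(W)}.$$
The function $H_\alpha$ is bounded and continuous on $\Omega$, because it is a Gaussian smoothing of a bounded function. Let $t\to\infty$. By Lemma~\ref{clt},
$$\lim\cor(\Phi(W))\ge\E[\Phi(\zeta)H(\zeta^{(\alpha)})]\ge\E[\Phi(\zeta)H(\zeta)]-\E|\Phi(\zeta)-\Phi(\zeta^{(\alpha)})| .$$
The second inequality holds because $\zeta^{(\alpha)}$ and $\zeta$ have the same distribution. The last term tends to zero as $\alpha\to1$. Together with (\ref{value}), this proves (\ref{goal}).
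\end{proof}

\subsection{The Tester}

\begin{theorem}\label{main}
Let $C$ be a stable class that is closed under projections. For every $\epsilon>0$ there is $m=m(C,\epsilon)$ such that, for every $n\ge m$,
\begin{enumerate}
\item {\bf TesterStable$C$}$(f,m)$ is a one-sided non-adaptive $\epsilon$-tester for $C_n$ that makes $2^m$ queries.
\item The output $F$ of {\bf Project}$(f,m)$ satisfies $|\dist(F,C_m)-\dist(f,C_n)|\le\epsilon/2$ with probability at least $2/3$.
\end{enumerate}
In particular, $C$ is one-sided testable and estimable.
\end{theorem}
\begin{proof}
We first show that $\dist(F,C_n)=\dist(F,C_m)$ for every Boolean function $F$ on $Q_m$. Adding irrelevant variables is a projection, so $\dist(F,C_n)\le\dist(F,C_m)$. Conversely, let $h\in C_n$. Substitute $y_i$ for $x_i$ when $i\le m$, and $\sigma_iy_1$ for $x_i$ when $i>m$, where the $\sigma_i$ are independent uniform signs. The result is in $C_m$, and its expected distance from $F$ is the distance between $h$ and $F$ on $Q_n$.

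By Lemma~\ref{key}, we can apply Lemma~\ref{preserve} with $\min(\epsilon/2,1/3)$ in place of $\epsilon$. This gives $m$ and proves {\it 2}.

We now prove {\it 1}. If $f\in C_n$ then always $F\in C_m$, and the tester accepts. If $\dist(f,C_n)\ge\epsilon$ then, by {\it 2}, with probability at least $2/3$ we have $\dist(F,C_m)\ge\epsilon/2$, and the tester rejects.

When $n<m$, the whole function can be read with fewer than $2^m$ queries.
\end{proof}

The decision of the tester uses only the finite set $C_m$. So for fixed $C$ and $\epsilon$ it runs in time $O(n)$.

\section{Results}\label{results}

In this section we apply Theorem~\ref{main} to specific classes. For $0<\delta\le1/2$, the {\it noise sensitivity} of $h$ is $\NS_\delta(h)=\Pr[h(x)\ne h(x')]$, where $x$ is uniform and $x'$ is obtained by flipping each bit of $x$ independently with probability $\delta$. From the identity $\NS_\delta(h)=\frac12\sum_S(1-(1-2\delta)^{|S|})\hat h(S)^2$ we get, for $d\ge2$,
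$$\|h^{>d}\|^2\le3\,\NS_{1/d}(h)\qquad\mbox{and}\qquad\NS_\delta(h)\le\delta d+\|h^{>d}\|^2 .$$
So $C$ is stable if and only if $\NS_\delta(C):=\sup_{h\in C}\NS_\delta(h)$ tends to zero with $\delta$. By the union bound, a function of $k$ members of $C$ has noise sensitivity at most $k\,\NS_\delta(C)$.

\subsection{Testing Functions of Threshold Functions}

A {\it degree-$d$ threshold function} is the sign of a real polynomial of degree at most $d$. For $d=1$ it is a {\it halfspace}.

\begin{theorem}\label{ptf}
Fix $k$, $d$ and a nonempty set ${\cal G}$ of Boolean functions on $Q_k$. The class of all the functions $G(h_1,\ldots,h_k)$, where $G\in{\cal G}$ and $h_1,\ldots,h_k$ are degree-$d$ threshold functions, is one-sided testable. In particular, so are Halfspace and Intersection of $k$ Halfspaces.
\end{theorem}
\begin{proof}
Substituting literals does not increase the degree of a polynomial, so the class is closed under projections. It is stable by Lemma~\ref{peres} and the union bound. Now use Theorem~\ref{main}.
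\end{proof}

\subsection{Testing Size-$s$ Threshold Circuit and Size-$s$ ReLU Network}

A {\it size-$s$ threshold circuit} is a sequence of at most $s$ gates. Each gate applies $\sgn$ to an affine function of the variables and of the earlier gates, and the last gate is the output. In a {\it size-$s$ ReLU network}, every gate but the last applies $\max(0,\cdot)$ instead. The weights and the fan-in are not restricted.

\begin{theorem}
For every $s$, the classes size-$s$ Threshold Circuit and size-$s$ ReLU Network are one-sided testable.
\end{theorem}
\begin{proof}
A projection only negates and merges the weights of the variables, so both classes are closed under projections. Once we fix the signs of the inputs of the first $j-1$ gates, the input of gate $j$ is an affine function of $x$. So the output is a function of fewer than $2^s$ halfspaces, and both classes are stable. Now use Theorem~\ref{main}.
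\end{proof}

\subsection{Testing Votes and Classes with Forbidden Projections}

Theorem~\ref{main} does not require the functions to be built from a bounded number of parts. For $0<\gamma\le1$, a Boolean function $h$ on $Q_n$ is a {\it $\gamma$-vote} of $C$ if there is a distribution on $g\in C_n$ such that $h(x)\,\E_g[g(x)]\ge\gamma$ for all $x$. The $\gamma$-votes of halfspaces are the depth-two threshold circuits of arbitrary size whose top gate has normalized margin $\gamma$. The $(1/3)$-votes of depth-$k$ decision trees that query halfspaces are the functions computed by randomized trees of this kind with error at most $1/3$.

\begin{theorem}
Let $C$ be a stable class that is closed under projections. Then the following classes are one-sided testable and estimable.
\begin{enumerate}
\item The class of all $\gamma$-votes of $C$, for any fixed $\gamma$.
\item The class of all the functions in $C$ that have no projection in ${\cal F}$, for any finite or infinite family ${\cal F}$ of Boolean functions for which this class is nonempty.
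\end{enumerate}
\end{theorem}
\begin{proof}
The class in {\it 1} is closed under projections, since we can project each voter. If $h(x)\ne h(x')$, then $\Pr_g[g(x)\ne g(x')]\ge\gamma$. Hence $\NS_\delta(h)\le\NS_\delta(C)/\gamma$, and the class is stable. The class in {\it 2} is a subclass of $C$ and so is stable. It is closed under projections because a composition of projections is a projection. Now use Theorem~\ref{main}.
\end{proof}

\section{A Characterization of the Testable Classes}\label{general}

In this section we consider arbitrary testers, which may be adaptive.

\subsection{Testing with One-Sided Error}

We say that $C$ is {\it closed under adding and fixing variables} if adding an irrelevant variable maps $C_n$ into $C_{n+1}$, and fixing a variable to a constant maps $C_{n+1}$ into $C_n$.

\begin{theorem}\label{onesided}
Let $C$ be a stable symmetric class that is closed under adding and fixing variables. Then $C$ is one-sided testable if and only if it is closed under projections.
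\end{theorem}
\begin{proof}
One direction is Theorem~\ref{main}. For the other, suppose that $h\in C_N$ and $F=h_R\notin C_m$ for some projection $R=(\pi,\sigma)$ from $Q_m$ to $Q_N$. Let $\epsilon=2^{-m}$, and suppose that every $C_n$ has a one-sided $\epsilon$-tester that makes $q$ queries.

Take $n$ large. Choose distinct $j_1,\ldots,j_m\in[n]$ at random and put $f(x)=F(x_{j_1},\ldots,x_{j_m})$. If we fix the other $n-m$ variables in a function of $C_n$, we get a function of $C_m$, which differs from $F$ on at least one point. Hence $\dist(f,C_n)\ge\epsilon$.

Fix the random choices of the tester. This gives a decision tree of depth at most $q$. Since $C_n$ is finite, with probability $1$ this tree accepts every function in $C_n$. The tree contains fewer than $2^q$ query points. Partition $[n]$ into at most $2^{2^q}$ cells according to the columns of these points. With probability at least $1-mN2^{2^q}/n$, each of $j_1,\ldots,j_m$ lies in a cell of size at least $N$. In that case we can choose distinct $i_1,\ldots,i_N$ such that $i_\ell$ is in the cell of $j_{\pi(\ell)}$ for every $\ell$. The function
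$$x\mapsto h(\sigma_1x_{i_1},\ldots,\sigma_Nx_{i_N})$$
is in $C_n$ and agrees with $f$ on every query point of the tree. So the tree accepts $f$. For large $n$ the tester therefore accepts with probability greater than $1/3$, a contradiction.
\end{proof}

\subsection{Testing with Two-Sided Error}

A {\it random signed permutation} is a projection $P=(\pi,\sigma)$ from $Q_n$ to $Q_n$, where $\pi$ is a uniform permutation and $\sigma$ is uniform and independent of $\pi$. We first prove

\begin{lemma}\label{fool}
Let $Z$ and $W$ be regular systems of the same type on the same cubes. Let $\phi:\mathbb R^r\to[-1,1]$ be continuous. Let $h$ and $h'$ be sequences of Boolean functions with $\|h-\phi(Z)\|\le\eta+o(1)$ and $\|h'-\phi(W)\|\le\eta+o(1)$. Then, for every sequence of $q$-query algorithms, the probabilities of accepting $h_P$ and $h'_P$, for a random signed permutation $P$, differ by at most $2^qq\eta+o(1)$.
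\end{lemma}
\begin{proof}
An algorithm is a distribution on decision trees with at most $2^q$ leaves, and we may assume that every leaf has depth $q$. A leaf is described by points $x^1,\ldots,x^q$ and answers $b_1,\ldots,b_q$. The function $g_P$ reaches it with probability
$$L(g)=\E_P\prod_{a=1}^q\frac{1+b_a\,g(Px^a)}2 .$$
We use the same formula for functions $g$ with values in $[-1,1]$. Each $Px^a$ is uniform. So both $|L(h)-L(\phi(Z))|$ and $|L(h')-L(\phi(W))|$ are at most $q\eta/2+o(1)$.

It remains to show that $L(\phi(Z))-L(\phi(W))\to0$, uniformly over the leaves. If not, choose a sequence of leaves along which this difference stays away from zero. On a subsequence, the answers are fixed and the empirical distribution of the columns of $x^1,\ldots,x^q$ converges to some $\mu$. We have $Px^a=\sigma*u^a$, where $u^a_i=x^a_{\pi(i)}$. Any $j$ columns of $u^1,\ldots,u^q$ are a sample without replacement from the $n$ columns of $x^1,\ldots,x^q$, so their distribution tends to $\mu^j$. By Lemma~\ref{sample}, $L(\phi(Z))$ and $L(\phi(W))$ have the same limit, a contradiction.
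\end{proof}

\begin{lemma}\label{extend}
A regular system can be extended by a literal sequence, or by a flat sequence of any given degree $e$, after discarding finitely many terms.
\end{lemma}
\begin{proof}
For a literal, take a variable that no literal member uses. For a flat sequence, let $r$ be the size of the system and put $N=\lfloor n/(e(r+1))\rfloor$. Take $(r+1)N$ monomials of degree $e$ on disjoint sets of variables, and split them into $r+1$ groups of size $N$. The sums of the groups, divided by $\sqrt N$, are orthonormal. Their span contains a function $p$ of norm $1$ that is orthogonal to the $r$ members of the system. Every coefficient of $p$ is at most $N^{-1/2}$ in absolute value. For $0<c<e$, each row and each column of $M_c(p)$ has at most one nonzero entry. Hence $\kappa(p)\le N^{-1/2}\to0$.
\end{proof}

\begin{theorem}\label{twosided}
For a stable symmetric class $C$, the following are equivalent.
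\begin{enumerate}
\item $C$ is testable.
\item $C$ has the exchange property.
\item For every $\epsilon>0$ there is $m_0$ such that {\rm(\ref{pres})} holds for all $n\ge m\ge m_0$ and all Boolean functions $f$ on $Q_n$.
\item $C$ is estimable by non-adaptive algorithms.
\end{enumerate}
\end{theorem}
\begin{proof}
Lemma~\ref{preserve} shows that {\it 2} implies {\it 3}. If {\it 3} holds, run {\bf Project}$(f,m_0)$ and output $\dist(F,C_n)$, or read all of $f$ when $n<m_0$. For $\epsilon\le1/3$ this is an $\epsilon$-estimator, so {\it 4} holds. An $(\epsilon/3)$-estimator gives an $\epsilon$-tester, so {\it 4} implies {\it 1}.

We now assume {\it 1} and prove (\ref{goal}). Let $K=\E[\Phi(\zeta)^2]^{1/2}$. This is the limit of both $\|\Phi(Z)\|$ and $\|\Phi(W)\|$. Fix $\epsilon>0$, and let $q$ be the number of queries of the $\epsilon$-testers for $C$. Choose $0<\eta\le\sqrt\epsilon$ with $2^qq\eta<1/3$.

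Let $h\in C_{n_t}$ satisfy $\ip{\Phi(Z)}h=\cor(\Phi(Z))$. Choose $d$ such that $\|h^{>d}\|\le\eta/2$ for all $t$, and apply Lemma~\ref{reg} to $h^{\le d}$ with $\eta/2$. On a subsequence, we get a regular system $\bar Z$ that extends $Z$ and a polynomial $\Psi$ with $\|h-\Psi(\bar Z)\|\le\eta$. Let $\phi=\max(-1,\min(1,\Psi))$. Since $h$ is Boolean,
$$\big\|1-|\phi(\bar Z)|\big\|\le\|h-\phi(\bar Z)\|\le\eta .$$
By Lemma~\ref{extend}, we can extend $W$ to a regular system $\bar W$ of the same type as $\bar Z$. Put $h'=\sgn(\phi(\bar W))$. By Lemma~\ref{clt}, $\bar Z$ and $\bar W$ have the same limit distribution. Therefore
$$\|h'-\phi(\bar W)\|=\big\|1-|\phi(\bar W)|\big\|\le\eta+o(1)$$
and $\ip{\Phi(W)}{\phi(\bar W)}-\ip{\Phi(Z)}{\phi(\bar Z)}\to0$. It follows that
$$\ip{\Phi(W)}{h'}\ge\cor(\Phi(Z))-2K\eta-o(1).$$

Since $C$ is symmetric, the tester accepts $h_P$ with probability at least $2/3$. By Lemma~\ref{fool}, for large $t$ it accepts $h'_P$ with probability greater than $1/3$. All the functions $h'_P$ have the same distance from $C_{n_t}$. Hence $\dist(h',C_{n_t})<\epsilon$, and some $h''\in C_{n_t}$ satisfies $\|h'-h''\|\le2\sqrt\epsilon$. Thus
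$$\lim\cor(\Phi(W))\ge\lim\cor(\Phi(Z))-4K\sqrt\epsilon .$$
Since $\epsilon$ is arbitrary, (\ref{goal}) follows.
\end{proof}

\begin{remark}\label{nobound}
{\rm The number of queries in Theorem~\ref{main} must depend on the class, and not only on $\epsilon$ and on a bound for $\NS_\delta(C)$. For odd $k$, consider the halfspaces that depend on at most $k$ variables. These classes are closed under projections, and all of them satisfy $\NS_\delta=O(\sqrt\delta)$ with the same constant. Take $n=k^2$. The majority of $k$ variables is in the class, and the majority of all $n$ variables has distance $1/2-o(1)$ from it as $k\to\infty$. Each of the two is the sign of a flat linear form of norm $1$. Apply Lemma~\ref{fool} with $\phi$ a sufficiently good continuous approximation of $\sgn$. It shows that no fixed number of queries suffices to $(1/4)$-test all these classes.}
\end{remark}

\section*{Appendix A}

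Apart from elementary probability and the method of moments, the proofs rely on the following known results. The last one is used only for the examples.

\begin{lemma}{\bf Bonami's Inequality} {\rm\cite[Chapter~9]{OD14}}.
If $p:Q_n\to\mathbb R$ has degree at most $d$ and $j\ge2$, then $\E[|p|^j]^{1/j}\le(j-1)^{d/2}\|p\|$.
\end{lemma}

\begin{lemma}{\bf Ultraproducts} {\rm\cite{Hei80}}.
Let $({\cal H}_t)$ be Hilbert spaces and let $\U$ be an ultrafilter on the indices. The norm-bounded sequences $(u_t)$, $u_t\in{\cal H}_t$, with the inner product $\lim_\U\ip{u_t}{v_t}$ and modulo the sequences of norm zero, form a Hilbert space.
\end{lemma}

\begin{lemma}\label{peres}{\bf Stability of Threshold Functions} {\rm\cite{Per04,DHK10}}.
Every halfspace $h$ satisfies $\NS_\delta(h)=O(\sqrt\delta)$, with an absolute constant. For every $d$ there are $A_d,c_d>0$ such that every degree-$d$ threshold function $h$, on any number of variables, satisfies $\NS_\delta(h)\le A_d\,\delta^{c_d}$.
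\end{lemma}

\end{document}
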